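\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\ball}{\mathbb{B}}
\newcommand{\Lip}{\mathrm{Lip}}

\begin{document}
\title[Ma\~n\'e's conjecture for hyperbolic minimizing sets]{Ma\~n\'e's conjecture in the smooth topology for hyperbolic minimizing sets}
\author{Claude}
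\date{Autonomous unpublished manuscript}
\keywords{Ma\~n\'e's conjecture, Aubry set, Anosov flow, penalized action, ergodic optimization}

\begin{abstract}
Ma\~n\'e conjectured that adding a generic smooth potential to a Tonelli Lagrangian reduces its Aubry set to one hyperbolic periodic orbit or fixed point. When the minimizing set is hyperbolic, Contreras proved this in the $C^2$ topology. We prove it under the same assumption in every $C^k$ topology, $2\le k\le\infty$, and in every dimension. The result applies to the quadratically penalized action of any transitive Anosov flow, and to geodesic flows in negative curvature. The main new step is a rigidity statement: a typical hyperbolic minimizing set has linear complexity. If it is not periodic, it then contains four orbit segments whose actions satisfy an almost exact identity, and we show that such identities have probability zero.
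\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

Let $M$ be a closed connected manifold of dimension $d+1\ge2$. Let $L:TM\to\R$ be a $C^\infty$ Tonelli Lagrangian, that is, $L$ is superlinear and has positive definite Hessian in each fiber. A \emph{potential} is a function $\phi\in C^2(M)$.

\begin{definition}
Let $\phi$ be a potential.
\begin{enumerate}
\item A compactly supported probability measure $\nu$ on $TM$ is \emph{closed} if $\int df(x)v\,d\nu=0$ for every $f\in C^1(M)$. The \emph{critical value} is
\[
c(\phi):=-\min\Big\{\int (L+\phi)\,d\nu:\ \nu\text{ closed}\Big\},
\]
and the measures attaining the minimum are called \emph{minimizing}.
\item A compact subset of an energy level, invariant under the Euler--Lagrange flow of $L+\phi$, is \emph{hyperbolic} if it contains no fixed point and is uniformly hyperbolic for the flow restricted to that level.
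\end{enumerate}
\end{definition}

We use the following facts on the Aubry set and the Ma\~n\'e set of $L+\phi$; see \cite{CI,Fa} for the first two and \cite{Be,CP} for the third.
\begin{itemize}
\item[(F1)] The Aubry set is compact, invariant, of energy $c(\phi)$, and is a Lipschitz graph over its projection to $M$. The minimizing measures are exactly the invariant measures it supports.
\item[(F2)] There is a Lipschitz function $u:M\to\R$ such that the action of $L+\phi+c(\phi)$ along any curve from $x$ to $y$ is at least $u(y)-u(x)$. For any such $u$, equality holds along the orbits of the Aubry set.
\item[(F3)] The Ma\~n\'e set contains the Aubry set, has the same energy, and is upper semicontinuous in $\phi\in C^2(M)$. The two sets coincide when the Aubry set is transitive.
\end{itemize}

Ma\~n\'e's conjecture \cite{Ma1,Ma2} asserts that for a generic $\phi\in C^\infty(M)$ the Aubry set is a hyperbolic periodic orbit or fixed point. We prove it in the hyperbolic case.

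\begin{theorem}\label{T:main}
Let $2\le k\le\infty$, and let $\cP^k$ be the set of $\phi\in C^k(M)$ for which the Aubry set of $L+\phi$ is a single hyperbolic periodic orbit. Then $\cP^k$ is open in $C^k(M)$. Its closure contains every $\phi\in C^k(M)$ such that $L+\phi$ has an ergodic minimizing measure with hyperbolic support.

In particular, $\cP^k$ is open and dense in the open set of potentials whose Ma\~n\'e set is hyperbolic.
\end{theorem}

We deduce Theorem~\ref{T:main} from an almost sure statement, of the kind predicted by Hunt and Ott \cite{HO} in ergodic optimization.

\begin{theorem}\label{T:as}
Let $10\le r<\infty$ be an integer. There are functions $e_j\in C^\infty(M)$ with $\sum_{j\ge1}\|e_j\|_{C^r}\le1$ and the following property. Let $\phi_0\in C^r(M)$ and $\vartheta>0$, and let $\xi_j$ be independent and uniformly distributed in $[-\vartheta,\vartheta]$. Put
\[
\phi:=\phi_0+\sum_{j\ge1}\xi_je_j .
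\]
Then almost surely $L+\phi$ has a unique minimizing measure, and if the support of this measure is hyperbolic, it is a periodic orbit.
\end{theorem}

Both theorems are proved in Section~\ref{S:end}. Our first application concerns the penalized action $\int\big(\phi\circ z+C\|V\circ z-z'\|\big)\,ds$ of a hyperbolic flow, which Su and Thieullen \cite{ST} use to construct Lipschitz subactions. Squaring the penalty gives a Tonelli Lagrangian, and we can describe its typical minimizers.

\begin{corollary}\label{C:anosov}
Let $V$ be a smooth vector field generating a transitive Anosov flow on a closed Riemannian manifold $M$. There is $\epsilon_0>0$ such that the following holds for all $C>0$ and $2\le k\le\infty$. For an open and dense set of $\phi$ in $\{\phi\in C^k(M):\|\phi\|_{C^2}<\epsilon_0C\}$, the Lagrangian $\phi(x)+C\|V(x)-v\|^2$ has a unique minimizing measure, and this measure is carried by a periodic orbit.
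\end{corollary}

The second application concerns the stable norm, which \cite{ST} also asks about in connection with the penalized action.

\begin{corollary}\label{C:stable}
Let $g$ be a smooth metric of negative curvature on a closed manifold of any dimension, and let $\omega$ be a closed, non-exact smooth $1$-form. Then $g$ is a $C^\infty$ limit of conformal metrics $g'$ for which the supremum of $\int_z\omega/\mathrm{length}_{g'}(z)$ over closed curves $z$ is attained.
\end{corollary}

The article is organized as follows. Section~\ref{S:growth} shows that the action of a typical Lagrangian grows at least quadratically away from its minimizing measure. In Section~\ref{S:language} we deduce that a hyperbolic minimizing set has linear complexity. If it is not periodic, its language contains four long words $awb$, $awb'$, $a'wb$, $a'wb'$, which we call a rectangle. In Section~\ref{S:mixed} we show that the alternating sum of their actions is exponentially smaller than its second derivative with respect to the potential. Section~\ref{S:end} excludes this by the Borel--Cantelli lemma. The coding by Poincar\'e sections is described in Appendix~\ref{A:coding}.

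The closest earlier result is due to Contreras \cite{Co2,Co3}, who proved that $C^2$ generic hyperbolic Ma\~n\'e sets are periodic. Together with Contreras, Figalli and Rifford \cite{CFR}, this gives the $C^2$ conjecture on surfaces. Figalli and Rifford \cite{FR} close Aubry sets by $C^2$ small potentials under regularity assumptions on a critical solution or subsolution. The argument of Contreras goes back to his theorem on expanding maps \cite{Co1}, extended to Axiom A flows with H\"older or $C^1$ observables by Huang, Lian, Ma, Xu and Zhang \cite{HLMXZ}. It isolates a well-chosen periodic orbit by a bump function, whose higher derivatives are not small. In higher regularity, Gao, Shen and Zhang \cite{GSZ} proved typical periodicity for analytic expanding circle maps, by a one-dimensional argument.

We borrow several ideas. Using the concavity of the minimal action to obtain typical properties is due to Ma\~n\'e \cite{Ma1}. Short periodic approximations come from Bressaud and Quas \cite{BQ}. Random series were used in ergodic optimization by Bochi and Zhang \cite{BZ}. Hao, Koval and Li \cite{HKL} prove prevalence of periodicity for Lipschitz functions on subshifts of finite type, and use there that competing periodic orbits must have the same word frequencies; Lemma~\ref{L:freq} is a statement of this kind. The alternating sum of Section~\ref{S:mixed} is a version of Otal's cross-ratio \cite{Ot}.

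\begin{question}
Two problems are not settled here.
\begin{enumerate}
\item We say nothing about non-hyperbolic minimizing sets. Does Theorem~\ref{T:as} remain true if one only assumes that the transverse Lyapunov exponents of the minimizing measure are nonzero?
\item Does Corollary~\ref{C:anosov} hold for $C=\infty$, that is, for the minimization of $\int\phi\,d\mu$ over the invariant measures of an arbitrary fixed Anosov flow? Our proof uses the fact that the potential moves the orbits.
\end{enumerate}
\end{question}

\section{The quadratic growth of the action}\label{S:growth}

Fix $r\ge10$. Take an orthonormal basis of eigenfunctions of a Laplacian on $M$, ordered by eigenvalue. Their $C^r$ norms grow polynomially. Let $e_j$ be the $j$-th one, multiplied by a small constant and a large negative power of $j$, so that $\sum_j\|e_j\|_{C^r}\le1$. The coefficients of a smooth function decay faster than any power. Hence there is an integer $q\ge r$ such that every $g\in C^\infty(M)$ has an expansion
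\begin{equation}\label{E:expansion}
g=\sum_jg_je_j,\qquad \sum_jj\,|g_j|\le C\|g\|_{C^q}.
\end{equation}
For a closed measure $\nu$ put $\cE(\nu):=\int(L+\phi+c(\phi))\,d\nu\ge0$.

\begin{lemma}\label{L:growth}
Almost surely, $L+\phi$ has a unique minimizing measure $\mu$, and there is a constant $C$ such that for every Lipschitz $g:M\to\R$ and every closed $\nu$,
\[
\Big|\int g\,d\nu-\int g\,d\mu\Big|\le C\|g\|_{\Lip}\,\cE(\nu)^{1/(2q+2)} .
\]
\end{lemma}

\begin{proof}
Fix $j$ and all the other coordinates. The minimal action $m(\xi_j):=-c(\phi)$ is concave and $1$-Lipschitz on $\R$, so $-m''$ is a positive measure of mass at most $2$. By the Hardy--Littlewood maximal inequality, outside a set of $\xi_j$ of length at most $C/(Aj^2)$, the function $m$ is differentiable at $\xi_j$ and
\[
\forall\,h\in\R,\quad m(\xi_j+h)\ge m(\xi_j)+hm'(\xi_j)-\tfrac12Aj^2h^2 .
\]
By Fubini's theorem, almost surely there is an $A$ for which this holds for all $j$.

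Let $\mu$ be any minimizing measure. Then $\int e_j\,d\mu=m'(\xi_j)$. Thus all minimizing measures have the same projection to $M$, and they are equal by (F1). For $\nu$ closed,
\[
\cE(\nu)+h\int e_j\,d\nu\ge m(\xi_j+h)-m(\xi_j)\ge h\int e_j\,d\mu-\tfrac12Aj^2h^2 .
\]
Optimizing in $h$ gives $|\int e_j\,d(\nu-\mu)|\le j\sqrt{2A\cE(\nu)}$. By \eqref{E:expansion}, $|\int g\,d(\nu-\mu)|\le C\|g\|_{C^q}\cE(\nu)^{1/2}$ for smooth $g$. For Lipschitz $g$ and $\cE(\nu)\le1$, mollify at scale $\cE(\nu)^{1/(2q+2)}$. For $\cE(\nu)>1$ the inequality is trivial.
\end{proof}

\section{The language of a typical minimizing set}\label{S:language}

In Sections~\ref{S:language} and~\ref{S:mixed} we fix a potential $\phi$ satisfying Lemma~\ref{L:growth}. We assume that the support $\Lambda$ of its minimizing measure is hyperbolic and \emph{not} a periodic orbit. Put $\psi:=\phi+c(\phi)$. By (F1), $\Lambda$ is minimal and uniquely ergodic.

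We choose an adapted family coding $(\psi,\Lambda)$, as in Appendix~\ref{A:coding}. It provides a subshift of finite type $\Sigma$, constants $\gamma,\Gamma>0$, and an orbit for every itinerary in $\Sigma$. The orbit is cut into \emph{steps} by Poincar\'e sections. The set $\Lambda$ corresponds to an infinite, minimal, uniquely ergodic subshift $Z\subset\Sigma$. Constants $c,C>0$ may depend on $\phi$ and change from line to line.

The \emph{language} is the set of words occurring in $Z$. Let $p(n)$ be the number of its words of length $n$, and $\mu[w]>0$ the frequency of the word $w$. The function $p$ is strictly increasing. An \emph{$N$-cycle} is a periodic sequence $\nu$, with a chosen period called its length, all of whose subwords of length $N$ are in the language. We write $\nu[w]$ for the frequency of $w$ in $\nu$. The \emph{Rauzy graph} of order $N$ has the words of length $N$ of the language as vertices and those of length $N+1$ as edges. It is strongly connected.

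\begin{lemma}\label{L:freq}
There are integers $Q\ge4$ and $l_0$ such that $\nu[w]=\mu[w]$ for every $l\ge l_0$, every $Ql$-cycle $\nu$ and every word $w$ of length at most $l$.
\end{lemma}

\begin{proof}
\emph{Step 1: approximate equality.} Let $\nu$ be an $N$-cycle with $N\ge4l$, and let $\hat\nu$ be the closed measure carried by the corresponding periodic orbit of $L+\psi$. By Lemma~\ref{L:basic}, each step of this orbit is $Ce^{-\gamma N}$-close to a step of $\Lambda$ with the same letters within distance $N/3$. The action of a step minus the increment of the function $u$ of (F2) is Lipschitz in the endpoints and vanishes on $\Lambda$. Hence
\begin{equation}\label{E:cheap}
0\le\cE(\hat\nu)\le Ce^{-\gamma N}.
\end{equation}

Let $|w|\le l$. Define $g_w$ on the projection of $\Lambda$ as follows. On a step from which the itinerary begins with $w$, it is a fixed bump in time, supported in the middle of the step and normalized to have integral one. On the other steps it is zero. By (F1) and the separation property of Definition~\ref{D:family}, $g_w$ has Lipschitz norm at most $Ce^{\Gamma l}$, and we extend it to $M$ with such a norm. If $\tau_\mu$ and $\tau_\nu$ are the mean durations of a step, then
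\[
\int g_w\,d\mu=\frac{\mu[w]}{\tau_\mu},\qquad \int g_w\,d\hat\nu=\frac{\nu[w]}{\tau_\nu}+O(e^{\Gamma l-\gamma N}).
\]
Apply Lemma~\ref{L:growth} to $w$ and to the empty word, and take the quotient. For $Q$ large, $N=Ql$ and $l$ large, we obtain
\begin{equation}\label{E:approx}
|\nu[w]-\mu[w]|\le e^{-l}.
\end{equation}

\emph{Step 2: short cycles.} A subshift of finite type with $n$ symbols and entropy $h$ has a periodic point of period at most $1+ne^{1-h}$ \cite{BQ}. Take as symbols the words of length $N$ of the language, and allow a transition when the concatenation is in the language. There are $p(N)=e^{Nh(Z)+o(N)}$ symbols and the entropy is at least $Nh(Z)$. So there is an $N$-cycle of length $e^{o(N)}$.

\emph{Step 3: exact equality.} Let $\nu_l$ be a $Ql$-cycle of length $e^{o(l)}$. For $|w|\le l$, the numbers $\nu_l[w]$ and $\nu_{l+1}[w]$ are rationals with denominators $e^{o(l)}$, and they differ by at most $2e^{-l}$. They are therefore equal for $l$ large. Letting the index tend to infinity gives $\nu_l[w]=\mu[w]$. In particular every word of length $l$ of the language occurs in $\nu_l$, so $p(l)=e^{o(l)}$.

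Any $Ql$-cycle is a closed path in the Rauzy graph of order $Ql-1$. It decomposes into simple closed paths, of length at most $p(Ql)=e^{o(l)}$. By \eqref{E:approx} and the same comparison of rationals, each of them has the frequencies of $\nu_l$.
\end{proof}

Put $l_m:=l_0Q^m$, and let $D_m$ be the least common denominator of the numbers $\mu[w]$ with $|w|=l_m$. Then $D_m$ divides $D_{m+1}$. By Lemma~\ref{L:freq}, it also divides the length of every closed path in the Rauzy graph of order $l_{m+1}$. Therefore
\begin{equation}\label{E:D}
l_m\le p(l_m)\le D_m\le p(l_{m+1}),
\end{equation}
and there is a \emph{phase} $\theta_m:Z\to\Z/D_m\Z$ which depends only on $l_{m+1}$ consecutive letters and increases by one under the shift. Each value of $\theta_m$ has measure $1/D_m$. Since $p$ is strictly increasing, \eqref{E:D} gives $D_{m+2}>D_m$, and so $D_{m+2}\ge2D_m$.

\begin{lemma}\label{L:linear}
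We have $D_m\le Cl_m$. Consequently $p(n)\le Cn$, every word $w$ of length $n$ of the language satisfies $c/n\le\mu[w]\le C/n$, and two occurrences of $w$ in a point of $Z$ are at least $cn$ apart.
\end{lemma}

\begin{proof}
\emph{Step 1.} We claim that two paths of length $D_m$ with the same endpoints in the Rauzy graph of order $l_{m+2}$ coincide. Close them up by the same return path. By Lemma~\ref{L:freq}, the two cycles contain each word of length $l_{m+1}$ equally often. So the suffixes of length $l_{m+1}$ of the successive vertices form the same multiset for both paths. These $D_m$ suffixes have distinct phases $\theta_m$, and the phase fixes the position along the path. This proves the claim.

The first vertex of such a path determines the phase $\theta_{m+1}$ of the last one. Each vertex has measure at least $1/D_{m+2}$, so at most $D_{m+2}/D_{m+1}$ vertices have a given phase. Hence $p(D_m)\le D_{m+2}^2/D_{m+1}$.

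\emph{Step 2.} Put $E_m:=D_m/l_m$ and $j:=\lfloor\log_QE_m\rfloor-1$, and suppose $j\ge2$. Then $l_{m+j+1}\le D_m$, and \eqref{E:D} gives
\begin{equation}\label{E:moore}
D_{m+j}\le p(D_m)\le D_{m+2}^2/D_{m+1}.
\end{equation}
Since $D_{m+j}\ge2^{(j-3)/2}D_{m+2}$, we get $D_{m+2}\ge2^{(j-3)/2}D_m$. Thus $E_{m+2}\ge cE_m^{1+2a}$, where $a:=1/(4\log_2Q)$.

If $E_m$ were unbounded, there would be an $m_0$ with $\log E_{m_0+2i}\ge(1+a)^i$ for all $i\ge0$. Take $m=m_0+2i$ in \eqref{E:moore}. Then $j$ grows at least exponentially in $i$, so $\log D_{m+j}\ge(1+a)^{\lfloor j/2\rfloor}$ grows at least doubly exponentially in $i$. But $\log D_{m+2}^2\le2\log p(l_{m+3})\le Cl_{m+3}$ grows at most exponentially. This is a contradiction.

\emph{Step 3.} If $l_{m+1}\le n<l_{m+2}$, a word of length $n$ has frequency at least $1/D_{m+2}$. It determines $\theta_m$, so its occurrences are congruent modulo $D_m$. The remaining assertions follow.
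\end{proof}

\begin{definition}
A \emph{rectangle of size $t$} consists of words $a,a',b,b'$ of length $t$ and a word $w$ of length at least $t$ such that
\begin{enumerate}
\item the last letters of $a,a'$ differ, and the first letters of $b,b'$ differ,
\item $awb$, $awb'$, $a'wb$ and $a'wb'$ are in the language.
\end{enumerate}
\end{definition}

\begin{lemma}\label{L:rectangle}
There is a constant $B$ such that, for infinitely many $t$, there is a rectangle of size $t$ with $|w|\le Bt$.
\end{lemma}

\begin{proof}
Let $n_m$ be the largest number of consecutive sites on which two points of $Z$ with different phases $\theta_m$ can agree. Then $n_m<l_{m+1}$. Also $n_m\ge cl_m$, because $\theta_m$ takes at least $l_m$ values and $p(n)\le Cn$. Choose such a pair of points $(z^m,z'^m)$, agreeing on $[-n_m,-1]$. By maximality they differ at site $0$.

Since $p(t)\le Ct$, there are infinitely many $t$ with $p(t+1)-p(t)\le C$. Fix one of them. If $n_m\ge t$, call \emph{type} of $m$ the pair of words spelled by $z^m$ and $z'^m$ on $[-t,t]$. Their common prefix of length $t$ has two right extensions, so there are at most $C$ choices for it. By Lemma~\ref{L:linear}, each choice has at most $C$ extensions to length $2t+1$. The number of types is thus bounded independently of $t$. As $n_m$ is comparable to $Q^m$, there are $m,m'$ of the same type with $t\le n_m<n_{m'}\le Bt$, where $B$ does not depend on $t$.

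Write $(z,z')$ and $(y,y')$ for the pairs at levels $m$ and $m'$. Since $n_{m'}>n_m$, we have $\theta_m(y)=\theta_m(y')$, whereas $\theta_m(z)\ne\theta_m(z')$. Exchanging primed and unprimed points if necessary, we may assume $\theta_m(z)\neq\theta_m(y)$. Let $[-N,t]$ be the longest interval ending at $t$ on which $z$ and $y$ agree. Then $N\ge t$ and $N+t+1\le n_m$.

Let $w$ be the word spelled by $z$ on $[-N,-1]$. Let $a,a'$ be the words spelled by $z,y$ on $[-N-t,-N-1]$, and $b,b'$ those spelled by $z,z'$ on $[0,t-1]$. Then $z,z',y,y'$ spell $awb$, $awb'$, $a'wb$, $a'wb'$ respectively.
\end{proof}

\section{The mixed action of a rectangle}\label{S:mixed}

We use the notation of Appendix~\ref{A:coding}. Let $w$ be a word of the language, placed on the sites $0,\dots,n$. Let $\ba,\ba'$ be two pasts and $\bb,\bb'$ two futures such that the four sequences $\ba w\bb$, $\ba w\bb'$, $\ba'w\bb$, $\ba'w\bb'$ are in $\Sigma$. For $\psi'\in\cU$ and $\omega\in\Sigma$, let $h^\omega_k$ be the action of step $k$ of the orbit of $L+\psi'$ with itinerary $\omega$.

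\begin{definition}
The \emph{mixed action} is the function of $\psi'$ given by
\[
\Delta(\ba,\ba';\bb,\bb'):=\sum_{k\in\Z}\big(h_k^{\ba w\bb}-h_k^{\ba w\bb'}-h_k^{\ba'w\bb}+h_k^{\ba'w\bb'}\big).
\]
\end{definition}

The series converges exponentially fast by Lemma~\ref{L:basic}. The mixed action is additive in the pair of pasts and in the pair of futures.

We express it by a Green function. The formal action of $\ba w\bb$ is a sum $S_\ba+S_w+S_\bb$ of functions of the configuration $x\in\ball^\Z$, where $S_\ba$ collects the steps $k<0$ and $S_\bb$ the steps $k\ge n$. For $s,s'\in[0,1]$ consider the \emph{interpolated action}
\[
sS_\ba+(1-s)S_{\ba'}+S_w+s'S_\bb+(1-s')S_{\bb'} .
\]
It is a convex combination of the four actions. At its critical configuration, let $G$ be the inverse of its Hessian, and put $f:=\nabla(S_\ba-S_{\ba'})$ and $f':=\nabla(S_\bb-S_{\bb'})$. On a finite interval with fixed boundary values, the critical value has mixed derivative $-\langle f,Gf'\rangle$ in $(s,s')$. Letting the interval exhaust $\Z$, we obtain
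\begin{equation}\label{E:green}
\Delta(\ba,\ba';\bb,\bb')=-\int_0^1\!\!\int_0^1\langle f,Gf'\rangle\,ds\,ds' .
\end{equation}
The bounded sequences $f$ and $f'$ are supported on the sites $\le0$ and $\ge n$ respectively. For $z\in Z$, let $G^z$ be the Green function of the orbit of $L+\psi$ with itinerary $z$.

\begin{lemma}\label{L:green}
There is $\alpha\in[2\gamma,\infty)$ such that the following holds for every $\epsilon\in(0,\gamma)$.
\begin{enumerate}
\item There are a constant $C_\epsilon$ and a neighborhood $\cU_\epsilon$ of $\psi$ such that, for every interpolated action with potential in $\cU_\epsilon$ and all $i\le j$,
\[
\|G(i,j)\|\le C_\epsilon e^{-\rho(i,j)},\quad \rho(i,j):=(\alpha-\epsilon)\big|[i,j]\cap[0,n]\big|+\gamma\big|[i,j]\setminus[0,n]\big| .
\]
\item If $n$ is large, then $w$ is spelled on $[0,n]$ by some $z\in Z$ such that, for $0\le\ell\le n/2$,
\[
\|G^z(\ell,n-\ell)\|\ge c_\epsilon\,e^{-\alpha(n-2\ell)-4\epsilon n}.
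\]
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{E:markov}, $\|G(i,k)\|\le C_1\|G(i,j)\|\,\|G(j,k)\|$ for $i\le j\le k$. So $\beta_N(z):=\log(C_1\|G^z(0,N)\|)$ is a continuous subadditive cocycle over $Z$. By Kingman's theorem, $\beta_N/N$ tends almost everywhere to a constant $-\alpha$, and $2\gamma\le\alpha<\infty$ by Lemma~\ref{L:basic}. Since $Z$ is uniquely ergodic, $\limsup\max_Z\beta_N/N\le-\alpha$ \cite[Theorem 1]{Fu}.

\emph{Item 1.} Choose $N$ with $\max_Z\beta_N<-(\alpha-\epsilon)N$. Far from both ends of $[0,n]$, and for a potential close to $\psi$, the critical configuration is close to that of a point of $Z$ spelling $w$. So are the entries of the Hessian. By the resolvent identity, $C_1\|G(i,i+N)\|\le e^{-(\alpha-\epsilon)N}$ for all blocks $[i,i+N]\subset[0,n]$, except those within a bounded distance of the ends. Multiply these bounds, and use the decay of Lemma~\ref{L:basic} elsewhere.

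\emph{Item 2.} By Lemma~\ref{L:linear}, the sets of points spelling $w$ on $[i,i+n]$, for $0\le i<cn$, are disjoint, and their union has measure bounded below. By Egorov's theorem, for $n$ large one of these points satisfies $\beta_{i+n}\ge-(\alpha+\epsilon)(i+n)$. Split $[0,i+n]$ at $i+\ell$ and $i+n-\ell$, and apply the upper bound to the two outer intervals. As $i\le n$, the shift of this point by $i$ has the required property.
\end{proof}

Suppose the generating functions depend on parameters, with bounded derivatives. The derivatives of the critical configuration, and so those of the Hessian $H$, are then bounded. We have $\partial G=-G(\partial H)G$, and
\[
\sum_ke^{-\rho(i,k)-\rho(k,j)}\le C(1+|i-j|)e^{-\rho(i,j)},
\]
where $\rho$ is extended symmetrically. Hence, if $f$ and $f'$ are bounded and supported on the sites $\le i$ and $\ge j$, with $0\le i\le j\le n$, every derivative $\tilde G$ of $G$ of order at most three satisfies
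\begin{equation}\label{E:pairing}
|\langle f,\tilde Gf'\rangle|\le C_\epsilon(1+n)^3e^{-(\alpha-\epsilon)(j-i)}\|f\|_\infty\|f'\|_\infty .
\end{equation}
Combining this with \eqref{E:green} and changing $\epsilon$, we obtain the following.

\begin{lemma}\label{L:upper}
For every $\epsilon>0$, on a neighborhood of $\psi$ in $C^r(M)$, the mixed action and its derivatives of order at most three are bounded by $C_\epsilon e^{-(\alpha-\epsilon)n}$. The neighborhood and the constant do not depend on $w$, the pasts or the futures.\qed
\end{lemma}

We now attach to a rectangle a function of the potential that depends on finitely many words only. Continue each possible word $a,a'$ to a past, and each possible word $b,b'$ to a future, by a rule fixed once for $\Sigma$. Let $\Delta_R$ be the resulting mixed action of the rectangle $R$.

The critical value is not known to be smooth in the potential, so we replace it by a periodic approximation. Choose a word of the language, of length between $t+1$ and $p(t)+t+1$, which begins and ends with the same $t$ letters. It defines a $t$-cycle $\nu$. Let $c_\nu(\phi')$ be the constant, when it exists, such that $\phi'+c_\nu(\phi')\in\cU$ and the periodic orbit of $L+\phi'+c_\nu(\phi')$ with itinerary $\nu$ has zero action. The derivative of the mean action per step with respect to this constant is the mean duration of a step, which is bounded below. So $c_\nu$ is unique. By \eqref{E:cheap} and the implicit function theorem, for $t$ large it is defined on a fixed neighborhood of $\phi$, has bounded derivatives up to order three, and satisfies
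\begin{equation}\label{E:cnu}
|c_\nu(\phi)-c(\phi)|\le Ce^{-\gamma t}.
\end{equation}
Put
\[
F(\phi'):=\Delta_R\big(\phi'+c_\nu(\phi')\big),\qquad \delta:=\gamma/40 .
\]

\begin{proposition}\label{P:key}
Let $R$ be a rectangle of size $t$ with $|w|=n+1\le Bt$, and put $\sigma:=e^{-\alpha n}$. If $t$ is large enough, then
\begin{enumerate}
\item the derivatives of $F$ of order at most three are bounded by $\sigma e^{\delta t/2}$ on the ball of $C^r(M)$ with center $\phi$ and radius $e^{-3\delta t}$,
\item $|F(\phi)|\le\sigma e^{-20\delta t}$,
\item there are $g_1,g_2\in C^\infty(M)$ with $\|g_i\|_{C^q}\le e^{\delta t/8}$ and $|F''(\phi)(g_1,g_2)|\ge\sigma$.
\end{enumerate}
\end{proposition}

\begin{proof}
We put $\ell:=\lfloor\eta t\rfloor$. We choose $\eta$ small, then $\epsilon$ small compared with $\eta/B$, and then $t$ large. Item 1 follows from Lemma~\ref{L:upper} and the chain rule.

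For the other two items we change the continuations. Choose pasts $\ba,\ba'$ ending with $a,a'$ such that $\ba w$ and $\ba'w$ extend to points of $Z$. Choose futures $\bb,\bb'$ in the same way. By additivity, $\Delta_R-\Delta(\ba,\ba';\bb,\bb')$ is a sum of four mixed actions. In each of them the four itineraries share one of the words $aw,a'w,wb,wb'$. By Lemma~\ref{L:upper}, this difference and its derivatives are $O(\sigma e^{\epsilon n-\gamma t})$, which is negligible in both items. So we may assume $\Delta_R=\Delta(\ba,\ba';\bb,\bb')$. Every subword of length $t$ of the four itineraries is now in the language.

\medskip
\emph{Item 2.} Let $\omega\in\Sigma$ have a past and a future which each extend to points of $Z$. Its \emph{excess} is
\[
\cA(\omega):=\sum_k\big(h_k^\omega-u(x^\omega_{k+1})+u(x^\omega_k)\big),
\]
computed for the potential $\psi$, where $x^\omega_k$ are the endpoints of the steps. By (F2) and Lemma~\ref{L:basic}, it is finite, nonnegative, and zero on $Z$. The terms in $u$ telescope, so at $\psi$ a mixed action is the alternating sum of the four excesses.

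Since $awb$ is in the language, there is a point $\ba_1w\bb_1\in Z$ with $\ba_1$ ending in $a$ and $\bb_1$ beginning with $b$. There is also a point $\ba w\bb_2\in Z$. Then
\[
\cA(\ba w\bb_1)\le\cA(\ba w\bb_1)+\cA(\ba_1w\bb_2)=\Delta(\ba,\ba_1;\bb_1,\bb_2)\le Ce^{-(\alpha-\epsilon)(n+t)},
\]
because these four itineraries share the word $aw$. Symmetrically, $\cA(\ba_1w\bb)$ satisfies the same bound. So does
\[
\cA(\ba w\bb)=\cA(\ba w\bb_1)+\cA(\ba_1w\bb)+\Delta(\ba,\ba_1;\bb,\bb_1).
\]
The same argument applies to the other three itineraries. Hence $|\Delta_R(\psi)|\le C\sigma e^{\epsilon n-\gamma t}$. By \eqref{E:cnu} and Lemma~\ref{L:upper}, $F(\phi)$ satisfies the same bound, which proves item 2.

\medskip
\emph{Item 3, Step 1: the perturbations.} Let $z$ be given by Lemma~\ref{L:green}(2). Choose unit covectors $X,Y$ with
\begin{equation}\label{E:XY}
|\langle X,G^z(\ell,n-\ell)Y\rangle|\ge c\,e^{-\alpha(n-2\ell)-4\epsilon n}.
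\end{equation}
By Lemma~\ref{L:force}, there is a smooth potential $\lambda_1$ whose first variation on step $\ell-1$ of $z$ has gradient $0$ at site $\ell-1$ and $X$ at site $\ell$. There is also a $\lambda_2$ whose first variation on step $n-\ell$ has gradient $Y$ at site $n-\ell$ and $0$ at site $n-\ell+1$. Both have bounded $C^q$ norm and are supported away from the sections.

Let $U$ be the word spelled by $awb$ on $[-1,\ell-1]$, and $U'$ the word it spells on $[n-\ell+1,n+1]$. Say that step $k$ of an itinerary is \emph{$1$-marked} if the itinerary spells $U$ on $[k-\ell,k]$, and \emph{$2$-marked} if it spells $U'$ on $[k+1,k+\ell+1]$.

By the separation property, near the support of $\lambda_i$ the $i$-marked steps of $\Lambda$ are at distance at least $ce^{-\Gamma\ell}$ from the other steps. Multiplying $\lambda_i$ by a cutoff, we obtain a smooth $g_i$ which equals $\lambda_i$ within distance $ce^{-\Gamma\ell}$ of the $i$-marked steps of $\Lambda$, and vanishes within that distance of the others. We have $\|g_i\|_{C^q}\le Ce^{q\Gamma\ell}\le e^{\delta t/8}$ for $\eta$ small.

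Consider the potential $\phi+c_\nu(\phi)$. By Lemma~\ref{L:basic} and \eqref{E:cnu}, each step of our four orbits, and of the periodic orbit $\nu$, is $Ce^{-\gamma t}$-close to a step of $\Lambda$ with the same marks. This distance is much smaller than $e^{-\Gamma\ell}$. So for $\zeta=(\zeta_1,\zeta_2)$ near $0$, adding $\zeta_1g_1+\zeta_2g_2$ has the same effect on these five orbits as adding $\zeta_i\lambda_i$ on the $i$-marked steps only, for $i=1,2$.

We compute with this second description. In it, the derivatives of the generating functions with respect to $\zeta$ are bounded independently of $t$. In particular, so are those of $c_\nu(\phi+\zeta_1g_1+\zeta_2g_2)$ at $\zeta=0$.

\emph{Step 2: the second derivative.} The steps $k<\ell$ do not depend on the future, and the steps $k\ge n-\ell$ do not depend on the past. The steps in between depend on neither. So \eqref{E:green} remains valid for $F(\phi+\zeta_1g_1+\zeta_2g_2)$, with
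\[
f=f_0+\zeta_1f_1,\qquad f'=f'_0+\zeta_2f_1' .
\]
Here $f_0$ comes from the steps $k<0$. The term $\zeta_1f_1$ comes from the steps $0\le k<\ell$, on which the two pasts differ only by their $1$-marks. The sequences $f_0',f_1'$ are defined symmetrically. All four sequences have bounded derivatives in $\zeta$. They are supported on the sites $\le0$, $\le\ell$, $\ge n$ and $\ge n-\ell$ respectively.

Differentiate in $\zeta_1$ and $\zeta_2$ at $0$. Every term other than $\langle f_1,Gf_1'\rangle$ contains $f_0$, $f_0'$ or one of their derivatives. By \eqref{E:pairing},
\begin{equation}\label{E:second}
F''(\phi)(g_1,g_2)=-\int_0^1\!\!\int_0^1\langle f_1,Gf_1'\rangle\,ds\,ds'+O\big(n^3e^{-(\alpha-\epsilon)(n-\ell)}\big).
\end{equation}

\emph{Step 3: the main term.} Step $\ell-1$ is $1$-marked for $\ba$ but not for $\ba'$, since the two pasts differ at site $-1$. Suppose that step $\ell-1-j$, with $0<j<\ell$, is $1$-marked for one of the pasts. Then the prefix of $w$ of length $\ell-j$ occurs again in $w$ at distance $j$. By Lemma~\ref{L:linear}, $j\ge c\ell$.

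On $[\ell/2,n-\ell/2]$, the interpolated critical configuration is $Ce^{-\gamma\ell/2}$-close to that of $z$. Therefore $f_1$ is the sum of three terms: the covector $X$ at site $\ell$, an error $O(e^{-\gamma\ell/2})$ at the sites $\ell-1$ and $\ell$, and a bounded sequence supported on the sites $\le\ell-c\ell$. The same holds symmetrically for $f_1'$, with $Y$.

Finally, $G-G^z=-G(H-H^z)G^z$. The entries of $H-H^z$ are $O(e^{-\gamma\ell/2})$ on $[\ell/2,n-\ell/2]$ and are bounded elsewhere. Lemma~\ref{L:green}(1) gives
\[
\|G(\ell,n-\ell)-G^z(\ell,n-\ell)\|\le Cn\,e^{-(\alpha-\epsilon)(n-2\ell)-\gamma\ell/2}.
\]
Inserting these estimates in \eqref{E:second}, we get
\[
F''(\phi)(g_1,g_2)=-\langle X,G^z(\ell,n-\ell)Y\rangle+O\big(n^3e^{-(\alpha-\epsilon)(n-2\ell)-c\ell}\big),
\]
where $c>0$ is independent of $\epsilon$ and $\eta$. By \eqref{E:XY} and the choice of $\epsilon$, the first term dominates the error and has modulus larger than $3\sigma$.
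\end{proof}

\section{The almost sure periodicity}\label{S:end}

\begin{proof}[\bf Proof of Theorem~\ref{T:as}]
\emph{Step 1: a summable family of events.} Fix one of the countably many adapted families of Lemma~\ref{L:countable}, with its constant $\delta=\gamma/40$, and an integer $B$.

Call a word \emph{simple} if its length is at most $Bt$ and it has at most $Bj$ distinct subwords of length $j$, for every $j$. There are $e^{o(t)}$ simple words. Indeed, cut such a word into blocks of length $\lceil t^{1/3}\rceil$. There are $O(t^{1/3})$ distinct blocks, so listing them takes $O(t^{2/3})$ letters. The word is then specified by $O(t^{2/3})$ choices from this list.

A \emph{datum of size $t$} consists of
\begin{itemize}
\item simple words $a,a',w,b,b'$ and a simple word defining a periodic itinerary $\nu$, which together define a function $F$ as in Section~\ref{S:mixed},
\item a number $\sigma'=e^{-m}$, where $m$ is an integer with $0\le m\le t^2$,
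\item a direction $v$ of the form $e_i$, or $e_i+e_j$ with $i\neq j$, where $i,j\le e^{\delta t}$.
\end{itemize}
There are at most $e^{2\delta t+o(t)}$ data. For each of them, consider the event that $\Phi(\zeta):=F(\phi+\zeta v)$ is defined for $|\zeta|\le e^{-3\delta t}$ and satisfies
\begin{equation}\label{E:event}
|\Phi(0)|\le\sigma'e^{-20\delta t},\qquad|\Phi''(0)|\ge\sigma'e^{-\delta t},\qquad\sup_{|\zeta|\le e^{-3\delta t}}|\Phi'''(\zeta)|\le\sigma'e^{\delta t}.
\end{equation}

Cover a segment of direction $v$ in the parameter cube by $O(e^{3\delta t})$ intervals of length $e^{-3\delta t}$. If one of them meets the event, then for $t$ large the second derivative of $F$ along that interval has modulus at least $\frac12\sigma'e^{-\delta t}$ throughout. The part of the interval where $|F|\le\sigma'e^{-20\delta t}$ therefore has length $O(e^{-19\delta t/2})$. By Fubini's theorem the event has probability $O(e^{-13\delta t/2})$.

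The sum of these probabilities over all data and all sizes is finite. So almost surely, for every adapted family and every $B$, only finitely many of these events occur.

\emph{Step 2: conclusion.} Suppose that $\phi$ satisfies Lemma~\ref{L:growth} and that its minimizing measure has a hyperbolic, non-periodic support. By Lemmas~\ref{L:linear} and~\ref{L:rectangle}, for some $B$ and infinitely many $t$ there are a rectangle of size $t$ and a $t$-cycle $\nu$ given by simple words. Let $t$ be large and apply Proposition~\ref{P:key}. By its item 3 and \eqref{E:expansion}, there are $i,j$ with
\[
|F''(\phi)(e_i,e_j)|\ge ij\,\sigma e^{-\delta t/2}.
\]
Item 1 forces $ij\le e^{\delta t}$. By polarization, $|F''(\phi)(v,v)|\ge\frac23\sigma e^{-\delta t/2}$ for one of the directions $v$ allowed above. Choose $\sigma'=e^{-m}$ with $\sigma\le\sigma'<e\sigma$. Then \eqref{E:event} holds. This happens for infinitely many $t$, so $\phi$ lies in the null set of Step 1.
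\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{T:main}]
By (F3) and the persistence of hyperbolicity, the set of potentials with hyperbolic Ma\~n\'e set is $C^2$ open. If the Aubry set is one hyperbolic periodic orbit, it equals the Ma\~n\'e set. For nearby potentials the Ma\~n\'e set lies in an isolating neighborhood of that orbit and in a nearby energy level, so it is the continuation of the orbit. Thus $\cP^k$ is open in the $C^2$ topology.

We use the following standard reduction twice. Let $\Lambda$ be the support of an ergodic minimizing measure of $L+\phi$. Let $\chi\ge0$ be a smooth function, arbitrarily small in $C^\infty(M)$, which vanishes exactly on the projection of $\Lambda$ and is flat there. Adding $\chi$ changes neither the critical value nor the flow and its derivative along $\Lambda$. A function $u$ as in (F2) for $L+\phi$ also serves for $L+\phi+\chi$, so $\chi$ vanishes on the new Aubry set. By (F1) and (F3), the new Aubry and Ma\~n\'e sets both equal $\Lambda$.

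Now let $\phi\in C^k(M)$ be as in the statement. After the reduction, its Ma\~n\'e set is hyperbolic, and this persists under small perturbations. Approximate $\phi$ by a smooth $\phi_0$. Take a finite $r\ge10$, with $r\ge k$ if $k<\infty$ and $r$ arbitrarily large if $k=\infty$. By Theorem~\ref{T:as} with $\vartheta$ small, some potential $C^r$ close to $\phi_0$ has a minimizing measure carried by a hyperbolic periodic orbit. A second reduction gives an element of $\cP^r$. A smooth approximation of it belongs to $\cP^k$, by openness.
\end{proof}

\begin{proof}[\bf Proof of Corollary~\ref{C:anosov}]
Dividing by $C$, we may assume $C=1$. Let $L=\|V(x)-v\|^2$. By transitivity, the Aubry and Ma\~n\'e sets of $L$ are the graph of $V$. In Hamiltonian coordinates this is the zero section. The linearized flow in the zero energy level is block triangular along it. The diagonal blocks are the derivative of the Anosov flow and its dual acting on the annihilator of $V$. So this set is hyperbolic. The Ma\~n\'e set remains hyperbolic on a $C^2$ ball of potentials, and Theorem~\ref{T:main} applies.
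\end{proof}

\begin{proof}[\bf Proof of Corollary~\ref{C:stable}]
Let $L=\frac12\|v\|_g^2-\omega(v)$. Its critical value is positive because $\omega$ is not exact, and its flow on the critical level is an Anosov geodesic flow. By Theorem~\ref{T:main} there are arbitrarily small $\phi\in\cP^\infty$. Put $c:=c(\phi)$ and $g':=(1+\phi/c)g$. The least action of $L+\phi+c$ over the parametrizations of a closed curve $z$ is
\[
\sqrt{2c}\,\mathrm{length}_{g'}(z)-\int_z\omega .
\]
By (F2), this is nonnegative for every $z$ and vanishes on the periodic minimizer.
\end{proof}

\appendix
\section{Local generating functions}\label{A:coding}

A \emph{hyperbolic pair} $(\psi,\Lambda)$ consists of a potential $\psi\in C^r(M)$ with $c(\psi)=0$ and a unique minimizing measure, together with the support $\Lambda$ of that measure, assumed hyperbolic. We describe the orbits near $\Lambda$ by a uniformly convex discrete action.

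\begin{definition}\label{D:family}
An \emph{adapted family} consists of a one-step subshift of finite type $\Sigma$, a ball $\ball\subset\R^d$ centered at $0$, an open ball $\cU\subset C^r(M)$, constants $\kappa,\Gamma>0$, and the following data.
\begin{enumerate}
\item Each letter gives an embedding of $\ball$ as a hypersurface of $M$. For each transition $(i,j)$, each $(x,y)\in\ball^2$ and each $\psi'\in\cU$, there is a \emph{step}: an extremal of $L+\psi'$ of zero energy from the point $x$ of section $i$ to the point $y$ of section $j$. Its duration is bounded below. The step and its action $h_{ij}(x,y;\psi')$ are $C^8$ functions of $(x,y,\psi')$ with bounded derivatives, and $\partial_x\partial_yh_{ij}$ has a bounded inverse.
\item For every $\omega\in\Sigma$ and all potentials $\psi_k\in\cU$, the Hessian $H$ of the formal action
\[
\sum_{k\in\Z}h_{\omega_k\omega_{k+1}}(x_k,x_{k+1};\psi_k)
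\]
satisfies $H\ge\kappa$ on $\ell^2$, at every configuration $x\in\ball^\Z$.
\item Every such action, and every convex combination of them, has a unique critical configuration, which lies in $(\frac12\ball)^\Z$. The same holds on finite intervals with zero boundary values. For a single itinerary $\omega$ and a single potential $\psi_k=\psi'$, the steps join into an orbit of $L+\psi'$.
\end{enumerate}
The family \emph{codes} $(\psi,\Lambda)$ if $\psi\in\cU$ and these orbits identify $\Lambda$ with the suspension of a subshift $Z\subset\Sigma$, with the following \emph{separation property}. If two steps of $\Lambda$ come within distance $ce^{-\Gamma l}$ of each other in $M$, at a distance bounded below from the sections, then their itineraries agree within $l$ sites of these steps.
\end{definition}

\begin{lemma}\label{L:countable}
There is a countable set of adapted families such that every hyperbolic pair is coded by one of them.
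\end{lemma}

\begin{proof}
Fix a pair $(\psi,\Lambda)$. The flow on $\Lambda$ is minimal and expansive, so $\Lambda$ has dimension one; see \cite{Bo} for minimal subsets of basic sets and \cite{KS,Ar} in general. Its local transversals are therefore totally disconnected. Using the graph property, choose as in \cite{BW} finitely many disjoint hypersurfaces of $M$ which are transverse to the projected orbits, whose boundaries avoid them, and whose return times are short. Let $T$ be the return map on the compact set of crossing points. By convexity of $L$, short extremals of a given energy and nonzero speed have no conjugate points. This gives the steps and item 1 near each pair $(x,Tx)$.

Along an orbit of $\Lambda$ we have $H\ge0$ by (F2). Hyperbolicity is equivalent to the uniform invertibility of $H$ on $\ell^2$ \cite{AMB}. So $H\ge3\kappa$ along $\Lambda$, for some $\kappa>0$. Choose $N_0$ such that a symmetric tridiagonal operator with the same bound on its entries is $\ge\kappa$ as soon as all its principal blocks of $N_0$ consecutive sites are $\ge2\kappa$. Such an $N_0$ exists, by localizing with a slowly varying partition of unity.

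Choose a small radius for $\ball$, and then a much smaller $\epsilon_1$. Cut the set of crossing points into clopen pieces of diameter less than $\epsilon_1$; these are the letters. Center a copy of $\ball$ at a point of each piece, and allow $(i,j)$ when $T$ maps a point of piece $i$ into piece $j$. Let $\cU$ be the ball of radius $\epsilon_1$ about $\psi$. On any $N_0$ consecutive sites, a configuration is close to an orbit segment of $\Lambda$. This gives item 2.

The bound $H\ge\kappa$ passes to convex combinations. It implies that $H^{-1}$ is uniformly bounded on $\ell^\infty$; see the first paragraph of the next proof. The gradient of the action at $x=0$ is $O(\epsilon_1)$, so the continuation method gives a critical configuration of size $O(\epsilon_1)$. It is unique, since the difference of two critical configurations lies in the kernel of an averaged Hessian. At a critical configuration, consecutive steps have the same tangential momentum and the same energy, and so the same velocity. This proves item 3.

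The pieces are at positive distance from each other. Hence every hyperbolic pair close enough to $(\psi,\Lambda)$, in the $C^r$ and Hausdorff topologies, has well-defined itineraries in $\Sigma$ and is coded by the same family. The separation property follows from (F1) and the Lipschitz bound on the return map and its inverse. The space of hyperbolic pairs is separable and metrizable, so countably many of these neighborhoods cover it.
\end{proof}

We write $G=H^{-1}$ for the \emph{Green function}, with $d\times d$ blocks $G(i,j)$.

\begin{lemma}\label{L:basic}
Each adapted family has a constant $\gamma>0$ with the following properties.
\begin{enumerate}
\item We have $ce^{-C|i-j|}\le\|G(i,j)\|\le Ce^{-2\gamma|i-j|}$. The blocks $G(j,j)^{-1}$ are bounded, and for $i\le j\le k$,
\begin{equation}\label{E:markov}
G(i,k)=G(i,j)\,G(j,j)^{-1}\,G(j,k).
\end{equation}
\item If two actions have the same terms within $N$ steps of site $k$, their critical configurations differ at site $k$ by at most $Ce^{-2\gamma N}$.
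\item The critical configuration depends on the potentials in a $C^4$ way, with derivatives bounded in $\ell^\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
The operator $H$ is tridiagonal and $\kappa\le H\le C$. The Neumann series of $H^{-1}$ in powers of $1-H/C$ gives the exponential decay, and hence boundedness on $\ell^\infty$.

We have $G(j,j)\ge1/C$. As functions of $i\le j$, both sides of \eqref{E:markov} are $\ell^2$ solutions of $Hv=0$ on the sites $<j$, with the same value at $j$. So they are equal. Let $G_-$ be the inverse of the restriction of $H$ to the sites $\le i$. Then $G(i,i+1)=-G_-(i,i)H(i,i+1)G(i+1,i+1)$, and the three factors have bounded inverses. With \eqref{E:markov} this gives the lower bound.

In item 2, the difference $v$ of the two configurations solves $\bar Hv=f$. Here $\bar H$ is an averaged Hessian, and $f$ is bounded and vanishes within distance $N-1$ of $k$. The decay of $\bar H^{-1}$ gives the estimate. Item 3 is the implicit function theorem in $\ell^\infty$.
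\end{proof}

The derivative of $h_{ij}(x,y;\psi)$ in the direction of a potential $\lambda$ is the integral of $\lambda$ along the step. We call it the \emph{first variation}.

\begin{lemma}\label{L:force}
Let $(\psi,\Lambda)$ be coded by an adapted family. For every step of $\Lambda$ and all covectors $X,Y$ of norm at most one, there is $\lambda\in C^\infty(M)$ whose first variation has gradient $(X,Y)$ at that step. The $C^q$ norm of $\lambda$ is bounded, and its support is at a distance bounded below from the sections, uniformly in the step.
\end{lemma}

\begin{proof}
Fix a step and a small ball around its midpoint. We claim that the gradients of the first variations of the functions $\lambda$ supported in this ball fill $\R^{2d}$. Otherwise there is a nonzero variation of the endpoints whose Jacobi field $J$ satisfies $\int d\lambda(J)\,dt=0$ for all such $\lambda$ vanishing on the step. Then $J$ is tangent to the step on an interval. Since the energy is fixed, $J$ is a constant multiple of the velocity on that interval, and hence along the whole step. The sections are transverse to the step, so the variation of the endpoints is zero, a contradiction.

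Thus $2d$ such functions give a basis of $\R^{2d}$. They still give a basis at nearby steps, and we conclude by compactness.
\end{proof}

\end{document}
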